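\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\thmref}[1]{Theorem~\ref{#1}}
\newcommand{\corref}[1]{Corollary~\ref{#1}}
\newcommand{\secref}[1]{\S\ref{#1}}
\newcommand{\propref}[1]{Proposition~\ref{#1}}
\newcommand{\lemref}[1]{Lemma~\ref{#1}}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\Sinfty}{\Sigma^{\infty}}
\newcommand{\sm}{\wedge}
\newcommand{\ra}{\rightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\cov}[1]{\langle #1 \rangle}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\type}{type}

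\begin{document}

\title{Type $n$ complexes of the lowest possible connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Bousfield showed that a finite complex of chromatic type $n+1$ has no reduced homology below degree $n+1$. We prove that, for simply connected $p$--torsion complexes, no other restriction can be seen in any finite range of dimensions. At every prime $p$, every $n$--connected space with finitely many nonzero homotopy groups, all of them finite $p$--groups, receives maps of arbitrarily high connectivity from finite complexes of type $n+1$.

In particular, there are complexes of type $n+1$ with bottom cell in dimension $n+1$. This completes Bousfield's classification of finite $p$--torsion suspensions by type and connectivity.
\end{abstract}

\maketitle

\section{Introduction} \label{introduction}

Finite spectra of every chromatic type exist, and much work has gone into finding manageable ones. Mitchell \cite{mitchell} and Jeff Smith \cite[Appendix C]{ravenel} split them off larger complexes with idempotents. The periodicity theorem \cite{hs} yields them as iterated cofibers. Recently Balderrama, Barhite, Kuhn, and Larson \cite{bbkl} found type 2 examples as fibers of maps between dual Brown--Gitler spectra. This paper is about the unstable form of the problem: how low can the bottom cell of a finite \emph{space} of a given type be?

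The answer is a basic constant of unstable chromatic homotopy theory. Bousfield \cite{b94} classified finite $p$--torsion suspensions, up to unstable Bousfield class, by their type and their connectivity, and one wants to know which pairs occur. His unstable localization $L_n^f$ is defined using a suspension of type $n+1$ whose connectivity is as low as possible, and the connectivity of such a complex is carried along as an unspecified parameter in later work \cite{b01, kuhn guide, heuts}.

Bousfield proved that the bottom cell of a complex of type $n+1$ has dimension at least $n+1$. Moore spaces attain this bound for $n=0$. For $n=1$ and $p$ odd, it is attained by the cofiber of the Adams map as desuspended by Cohen and Neisendorfer \cite{cn}. We know of no other case in which the least dimension has been determined, and the standard constructions give only upper bounds that are exponential in $n$.\footnote{The Freudenthal theorem gives a bound comparable to the difference between the dimensions of the top and bottom cells. This is at least $2p^n-1$, the length of the first Atiyah--Hirzebruch differential for $K(n)$. For complexes with $A(n)$--free cohomology, see \secref{margolis subsection}.}

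We show that the lower bound is attained for every $n$ and every prime. Moreover, the low-dimensional cells of the complex can be prescribed at will. The method is to lower the connectivity one step at a time, by approximating the loop space of one finite complex by another finite complex.

\section{Main Results}

\subsection{Background and conventions}

Fix a prime $p$ and an integer $n \geq 1$. Spaces have the homotopy type of CW complexes, and fibers, cofibers, limits, and colimits are taken in the homotopical sense. A map of spaces is \emph{$k$--connected} if its fibers are $(k-1)$--connected, and $X\cov{k}$ denotes the $k$--connected cover of $X$. A spectrum is \emph{$k$--connective} if its homotopy groups vanish in degrees below $k$.

A \emph{finite $p$--torsion complex} is a finite complex whose reduced integral homology groups are finite $p$--groups. Its \emph{type} is the least $i$ with $\widetilde{K(i)}_*(X) \neq 0$. We write $b(X)$ for the least $i$ with $\widetilde H_i(X;\Z) \neq 0$. When $X$ is simply connected, this is the dimension of its bottom cell. A connected space is \emph{$p$--finite} if it has finitely many nonzero homotopy groups, each a finite $p$--group.

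Here is Bousfield's lower bound.

\begin{prop}[\cite{b82}] \label{lower bound}
Suppose that the reduced homology groups of $X$ are finite $p$--groups and that $\widetilde{K(n)}_*(X) = 0$. Then $b(X) \geq n+1$.
\end{prop}

Indeed, the infinite symmetric product of $X$ is built from $X$ by pointed colimits \cite[Chapter 4]{df}. It is therefore $K(n)$--acyclic, and so are its retracts $K(H_i(X),i)$. But $K(\Z/p^r,i)$ is not $K(n)$--acyclic for $1 \leq i \leq n$ \cite{rw}.

We let $P_A$ denote nullification with respect to a connected space $A$ \cite{b94, df}. We say that \emph{$P_A$ kills $X$} if $P_AX \simeq *$.

\subsection{The main theorem and its consequences}

\begin{thm} \label{main thm}
The following conditions on a simply connected $p$--finite space $B$ are equivalent.
\begin{itemize}
\item[(a)] $B$ is $n$--connected.
\item[(b)] For every $N$, there is an $N$--connected map $Z \ra B$, where $Z$ is a finite $p$--torsion complex of type $n+1$.
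\item[(c)] $B$ is the mapping telescope of a sequence of finite $p$--torsion complexes of type $n+1$.
\end{itemize}
\end{thm}

Taking $B = K(\Z/p,b)$, and using \propref{lower bound}, answers the question of the introduction.

\begin{cor} \label{bottom cell cor}
There is a finite $p$--torsion complex $Z$ of type $n+1$ with $b(Z) = b$ if and only if $b \geq n+1$. One can take $Z$ to be simply connected, with $\pi_b(Z) = \Z/p$ and no other homotopy groups below any given degree.
\end{cor}

The theorem can also be phrased in terms of cells.

\begin{cor} \label{skeleton cor}
Let $X$ be an $n$--connected finite $p$--torsion complex, and let $N$ be any integer. Then $X$ can be made into a complex of type $n+1$ by attaching finitely many cells, all of dimension greater than $N$.
\end{cor}

\begin{ex}
Let $p=2$ and $n=1$. The spaces $\Sigma \mathbb RP^2$ and $\Sigma \mathbb RP^4$ are skeleta of finite complexes of type 2. Their suspension spectra are the dual Brown--Gitler spectra $T(3)$ and $T(5)$.
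\end{ex}

\begin{cor} \label{class cor}
Let $Y$ be a finite complex and let $x \in H^i(Y;\Z/p)$, with $i \geq n+2$. There is a map of finite complexes $f: Y' \ra Y$ such that $K(n)_*(f)$ is an isomorphism and $f^*(x) = 0$.
\end{cor}

Bousfield's classification \cite[Theorem 9.15]{b94} says that, for noncontractible finite $p$--torsion suspensions $X$ and $Y$,
\begin{equation} \label{classification}
P_X \text{ kills } Y \iff \type(X) \leq \type(Y) \text{ and } b(X) \leq b(Y).
\end{equation}
We can now say which classes occur.

\begin{cor} \label{classification cor}
The pairs $(\type(X), b(X))$ realized by noncontractible finite $p$--torsion suspensions are exactly the pairs $(t,b)$ with $t \geq 1$ and $b \geq t+1$.
\end{cor}

Barkan, Heuts, and Shi \cite{bhs} work with the functor $P_{\Sigma W}$, where $W$ is the wedge of a finite complex of type $n+1$ with the infinite complex $K(\Z/p,n+1)$. This functor turns out to be nullification with respect to a finite complex.

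\begin{thm} \label{finitary thm}
Let $V$ be a finite $p$--torsion complex of type $n+1$, and let $W = V \vee K(\Z/p,n+1)$. Let $Z$ be a simply connected finite $p$--torsion complex of type $n+1$ with $b(Z) = n+1$. Then $P_{\Sigma W} \simeq P_{\Sigma Z}$. In particular, $P_{\Sigma W}$ commutes with filtered colimits.
\end{thm}

\subsection{First steps in the proof of \thmref{main thm}}

Let $\C$ be the category of finite spectra with $p$--torsion homology and trivial $K(n)$--homology. These are the finite $p$--torsion spectra of type at least $n+1$ \cite{ravenel}.

\begin{defn}
A spectrum is \emph{acyclic} if it is a filtered colimit of objects of $\C$. A pointed space $X$ is \emph{acyclic} if $\Sinfty X$ is.
\end{defn}

The word will have only this meaning from now on. A finite spectrum is acyclic exactly when it lies in $\C$. Most of the paper is spent proving the next theorem.

\begin{thm} \label{loop thm}
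Let $V$ be a finite $(n+1)$--connected complex such that $\Omega V$ is acyclic.
\begin{itemize}
\item[(a)] For every $N$, there is an $N$--connected map $Z \ra \Omega V$ with $Z$ a finite acyclic complex.
\item[(b)] If $V$ is $(n+2)$--connected, then $Z$ can be chosen so that $\Omega Z$ is also acyclic.
\end{itemize}
\end{thm}

Part (b) allows the theorem to be applied repeatedly. We start with an approximation to $K(\Z/p,m)$ for very large $m$, supplied by stable homotopy theory, and loop it down to an approximation to $K(\Z/p,n+1)$.

The proof of (a) begins with the observation that $\Sinfty \Omega V$ is a \emph{finite} module over the ring spectrum $\Sinfty_+ \Omega V$. It follows that $\Omega V$ is acyclic in a uniform way, much as a torsion group may have bounded exponent. One then hopes to make the $N$--skeleton of $\Omega V$ acyclic by attaching cells whose dimensions differ from $N$ by an amount independent of $N$. For large $N$, such cells lie in the stable range, so they can be attached unstably. We carry this out for $\Omega V \vee \Sigma \Omega V$ and remove the second summand afterwards. This use of $X \vee \Sigma X$ to avoid a $K_0$ obstruction is Thomason's trick; see \cite{thomason, neeman}.

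Part (b) needs its own argument, since looping need not preserve periodic homology equivalences \cite{ls}.

Besides the nilpotence and periodicity theorems, the deep inputs are a theorem of Bousfield and of Dror Farjoun and Smith on nullifications, and the work of Carmeli, Schlank, and Yanovski on telescopic homology of Eilenberg--MacLane spaces.

\subsection{Organization of the paper}

In \secref{acyclic section} we set up our notion of bounded exponent and collect facts about acyclic spaces. In \secref{module section} we study modules over $\Sinfty_+ \Omega B$, which keep track of how cells can be attached to a space over $B$.

The proof of \thmref{main thm} occupies the next three sections. We construct the approximating complexes in \secref{part 1} and study their loop spaces in \secref{part 2}. In \secref{part 3} we deduce \thmref{loop thm}, and then \thmref{main thm}. The remaining consequences are proved in \secref{applications}.

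\section{Acyclic spectra and acyclic spaces} \label{acyclic section}

\subsection{Denominators}

Let $L$ be the finite localization of spectra away from $\C$ \cite{miller}. It is smashing, its kernel consists of the acyclic spectra, and on $p$--local spectra it is the functor $L_n^f$. A map of spaces is an \emph{$L$--equivalence} if $L\Sinfty_+$ makes it an equivalence. A map with acyclic fibers is an $L$--equivalence. In particular, a connected space with acyclic loop space is acyclic.

The following maps will play the role that the integers $p^k$ play for $p$--torsion groups.

\begin{defn}
A \emph{denominator} is a map $j: J \ra S$ such that $J$ is a finite $0$--connective spectrum and the cofiber $M(j)$ is acyclic. We say that $j$ \emph{annihilates} a map $f: D \ra Q$, of spectra or of modules over a ring spectrum, if $j \sm f: J \sm D \ra Q$ is null. We say that $j$ \emph{annihilates} $Q$ if it annihilates the identity map of $Q$.
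\end{defn}

Note that $M(j)$ is $0$--connective, and that a smash product of denominators is a denominator.

\begin{lem} \label{denominator lemma}
\begin{itemize}
\item[(a)] If $j$ annihilates $f: D \ra Q$, then $f$ extends over $M(j) \sm D$. If $j$ annihilates $Q$, then $Q$ is a retract of $M(j) \sm Q$, and so is acyclic, and $j$ annihilates $X \sm Q$ for every spectrum $X$.
\item[(b)] If $Q' \ra Q \ra Q''$ is a cofibration sequence, $j'$ annihilates $Q'$, and $j''$ annihilates $Q''$, then $j' \sm j''$ annihilates $Q$.
\item[(c)] Every compact acyclic module over a ring spectrum is annihilated by some denominator.
\item[(d)] Every map from a finite spectrum to an acyclic spectrum is annihilated by some denominator.
\end{itemize}
\end{lem}
\begin{proof}
Part (a) is immediate. For (b), the map $J'' \sm Q \ra Q$ lifts to $Q'$, and $j'$ annihilates the lift.

For (c), first let $F \in \C$. We construct finite spectra $S = M_0 \ra M_1 \ra \cdots \ra M_{n+1}$ such that $M_i$ has type $i$, the quotient $M_i/S$ is $1$--connective, and $F \ra F \sm M_i$ is split monic. Given $M_i$ with $i \leq n$, let $v$ be a $v_i$--self map of $M_i$, taking $v = p$ when $i=0$. The self map $F \sm v$ is nilpotent in every Morava $K$--theory, and hence is nilpotent \cite{hs}. Let $M_{i+1}$ be the cofiber of a power $v^k$ with $F \sm v^k$ null. The fiber of $S \ra M_{n+1}$ is then a denominator that annihilates $F$.

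Now write the fiber of $S \ra LS$ as a filtered colimit of spectra $F_{\alpha} \in \C$. An acyclic module $Q$ is the colimit of the modules $F_{\alpha} \sm Q$. If $Q$ is compact, it is a retract of one of these, and so is annihilated by any denominator that annihilates $F_{\alpha}$.

A map as in (d) factors through an object of $\C$, so (d) follows from (c).
\end{proof}

\begin{cor} \label{bounded cor}
If $V$ is a connected finite complex and $\Omega V$ is acyclic, then $\Sinfty \Omega V$ is annihilated by a denominator.
\end{cor}
\begin{proof}
As a module over $\Sinfty_+ \Omega V$, the sphere $S$ has one cell for each cell of $V$. Thus the fiber of the augmentation $\Sinfty_+ \Omega V \ra S$ is a compact module. Its underlying spectrum is $\Sinfty \Omega V$, so \lemref{denominator lemma}(c) applies.
\end{proof}

\subsection{Eilenberg--MacLane spaces}

We need two results of Carmeli, Schlank, and Yanovski. In their statement, and in \secref{module section}, $T(n)$ denotes the telescope of a $v_n$--self map.

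\begin{thm}[{\cite[Theorems E and A]{csy}}] \label{csy thm}
\begin{itemize}
\item[(a)] For $k \geq 0$, if $X$ is a $k$--connected $p$--finite space, then $L_k^f \Sinfty X = 0$.
\item[(b)] For any diagram of $T(n)$--local spectra indexed by a $p$--finite space, the natural norm map from its $T(n)$--local colimit to its limit is an equivalence.
\end{itemize}
\end{thm}

By (a) and passage to filtered colimits, every $n$--connected generalized Eilenberg--MacLane space (GEM) with $p$--torsion homotopy groups is acyclic. So is the spectrum $H\Z/p$.

\subsection{Loop spaces}

We use the following facts about nullification of connected spaces; see \cite[\S\S 3, 4, 7]{b94}, \cite{df}, and \cite{ds}.

\begin{itemize}
\item[(N1)] For simply connected $X$, there is a natural equivalence $P_A \Omega X \simeq \Omega P_{\Sigma A} X$.
\item[(N2)] $P_A$ kills the fiber of $X \ra P_AX$. If $P_A$ kills the fiber of a map $f$, then $P_A(f)$ is an equivalence.
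\item[(N3)] If $A$ is simply connected, and its reduced homology groups are finite $p$--groups, then the fiber of $P_{\Sigma^2 A}X \ra P_{\Sigma A}X$ is a GEM.
\end{itemize}
The space $P_AX$ is built from $X$ by attaching cones on $A$ and its suspensions. So $X \ra P_AX$ is an $L$--equivalence when $A$ is acyclic.

\begin{lem} \label{cone lemma}
Let $A$ be a connected acyclic space, let $X$ be simply connected, and let $X'$ be the cofiber of a map $\Sigma A \ra X$. Then $\Omega X \ra \Omega X'$ is an $L$--equivalence. In particular, $\Omega \Sigma A$ is acyclic.
\end{lem}
\begin{proof}
Since $P_{\Sigma A}X \simeq P_{\Sigma A}X'$, (N1) shows that $P_A \Omega X \simeq P_A \Omega X'$.
\end{proof}

The next lemma is a standard consequence of Bousfield's theory.

\begin{lem} \label{double loop lemma}
Let $V$ be a finite $(n+1)$--connected complex with $\Omega V$ acyclic. Then $(\Omega^2 V)\cov{n}$ is acyclic.
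\end{lem}
\begin{proof}
Let $G = \Omega V$. As $V$ is finite and acyclic, its homotopy groups are finite $p$--groups. Thus $G$ is $n$--connected and its reduced homology groups are finite $p$--groups. By (N1), $P_{\Sigma G}$ kills $V$. By (N3), $E = P_{\Sigma^2 G}V$ is then a GEM. The construction of $E$ shows that its homotopy groups are $p$--torsion, and that the fiber $F$ of $V \ra E$ is $(n+2)$--connected.

By (N2), $P_{\Sigma^2 G}$ kills $F$. By (N1), $P_G$ kills $\Omega^2 F$, so $\Omega^2 F$ is acyclic. The fibration sequence
$$ \Omega^2 F \ra (\Omega^2 V)\cov{n} \ra (\Omega^2 E)\cov{n}$$
therefore has acyclic fiber and acyclic base.
\end{proof}

\section{Modules over $\Sinfty_+ \Omega B$} \label{module section}

In this section, $B$ is a simply connected space with finitely generated homology groups, and $R = \Sinfty_+ \Omega B$. Left $R$--modules are the same as diagrams of spectra indexed by $B$, and the colimit of such a diagram $C$ is
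$$ \eps C = S \sm_R C.$$
The ring $R$ is $0$--connective with $\pi_0(R) = \Z$. So every $k$--connective module is built from cells $\Sigma^i R$ with $i \geq k$, and the compact modules are the \emph{finite} ones, those built from finitely many cells.

Let $I$ be the fiber of the augmentation $R \ra S$. It is an $R$--bimodule, and for each $C$ there is a cofibration sequence of left modules
\begin{equation} \label{I sequence}
I \sm_R C \ra C \ra \eps C,
\end{equation}
where $R$ acts on $\eps C$ through $S$. As a left module, $I$ is $0$--connective, and $\eps I \simeq \Sigma^{-1}\Sinfty B$. Thus $I$ has a cell structure with finitely many cells in each dimension.

\subsection{Attaching cells}

Given a pointed map $Y \ra B$ with fiber $F$, let $C(Y)$ be the cofiber of the map of $R$--modules $\Sinfty_+ F \ra S$. Then
$$ C(Y) \simeq \Sinfty \Sigma F \text{ as a spectrum, \quad and \quad} \eps C(Y) \simeq \Sinfty(B/Y),$$
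where $B/Y$ is the cofiber.

A pointed map $A \ra F$ determines an extension of $Y \ra B$ over the mapping cone $Y' = Y \cup CA$. Passage to fibers preserves pushouts of spaces over $B$. So there is a cofibration sequence of modules
\begin{equation} \label{cone sequence}
R \sm \Sinfty \Sigma A \ra C(Y) \ra C(Y'),
\end{equation}
whose first map is adjoint to $\Sinfty \Sigma A \ra \Sinfty \Sigma F$.

\begin{lem} \label{attaching lemma}
Let $Y \ra B$ be $k$--connected, with $k \geq 2$. Let $P$ be a finite module with cells in dimensions between $k+1$ and $2k$, and let $g: P \ra C(Y)$ be a module map. Then there is a $k$--connected map $Z \ra B$, where $Z$ is obtained from $Y$ by attaching one $i$--cell for each $i$--cell of $P$, such that $C(Z)$ is the cofiber of $g$.
\end{lem}
\begin{proof}
We use induction on the number of cells. Let $P$ be obtained from $P'$ by attaching a cell $\Sigma^{i+1}R$, and suppose that $Z' \ra B$, with fiber $F'$, realizes the restriction of $g$ to $P'$. Then $g$ induces a map $\Sigma^{i+1}R \ra C(Z')$ with the same cofiber as $g$. This map is an element of $\pi_i(\Sinfty F')$. As $F'$ is $(k-1)$--connected and $i \leq 2k-1$, the Freudenthal theorem shows that it comes from a map $S^i \ra F'$. Attach a cell along this map, and use (\ref{cone sequence}). The cell has dimension at least $k+1$, so the map to $B$ remains $k$--connected.
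\end{proof}

\subsection{The augmentation ideal}

Let $\K$ be the thick subcategory of finite modules $K$ such that $\eps K$ is acyclic. For the rest of this section we assume:
\begin{equation*} \tag{$\ast$}
\text{$B$ is $n$--connected and acyclic, and $(\Omega B)\cov{n}$ is acyclic.}
\end{equation*}

\begin{prop} \label{ideal prop}
As a left module, $I$ is a filtered colimit of modules in $\K$.
\end{prop}
\begin{proof}
Let $\mathcal L$ be the localizing subcategory generated by $\K$. Since $\K$ is a thick subcategory of compact objects, it suffices to show that $I \in \mathcal L$. We have $F \sm R \in \K$ for all $F \in \C$, so $\mathcal L$ contains every acyclic module.

Let $\pi = \pi_{n+1}(B)$, which is a finite $p$--group, and let $X = K(\pi,n+1)$. By ($\ast$), $\Omega B \ra \Omega X$ is an $L$--equivalence. This has two consequences. First, $LR$--modules are the same as diagrams of $L$--local spectra indexed by $X$. Second, $L_{n-1}^f I = 0$ by \thmref{csy thm}(a). As $I$ is $p$--torsion, it is therefore a filtered colimit of modules $F \sm I$, with $F$ a finite $p$--torsion spectrum of type at least $n$. Fix such an $F$. The fiber of $F \sm I \ra F \sm LI$ is acyclic, so it suffices to show that $F \sm LI \in \mathcal L$.

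We claim that $F \sm LS$ is a compact $LR$--module. Let $DF$ be the dual of $F$, and recall that the smash product of $DF$ with any $L$--local spectrum is $T(n)$--local. For an $LR$--module $Q$, \thmref{csy thm}(b) identifies the spectrum of module maps from $F \sm LS$ to $Q$ with
$$ \lim_X \, (DF \sm Q) \simeq L_{T(n)}\big(DF \sm \colim_X Q\big) \simeq DF \sm \colim_X Q.$$
This commutes with coproducts in $Q$, which proves the claim.

It follows that $F \sm LI$ is a compact $LR$--module. By the localization theorem of Thomason and Neeman \cite[Theorem 2.1]{neeman}, together with Thomason's trick, there is a finite $R$--module $P$ with
$$LP \simeq (F \sm LI) \vee \Sigma (F \sm LI).$$
Since $\eps I \simeq \Sigma^{-1}\Sinfty B$ is acyclic, $L\eps P = 0$. So $P \in \K$, and $LP = LS \sm P$ lies in $\mathcal L$. So does its retract $F \sm LI$.
\end{proof}

\subsection{A uniform factorization}

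The point of the next lemma is that the modules $K_i$ do not depend on $C$, on $P$, or on the map.

\begin{lem} \label{uniform lemma}
For each $c \geq 0$, there are modules $K_0, \dots, K_c \in \K$ with the following property. Let $N$ be an integer, let $C$ be an $N$--connective module, and let $P$ be a finite module with cells in dimensions at most $N+c$. Then every map $P \ra I \sm_R C$ factors through a module $K$ that has a filtration with $c+1$ quotients, the $i$th of which is a finite wedge of copies of $\Sigma^N K_i$.
\end{lem}
\begin{proof}
We choose integers $d_i$ and modules $K_i$ by downward induction, starting with $d_c = c$. Given $d_i$, use \propref{ideal prop} to choose a map $K_i \ra \Sigma^i I$, with $K_i \in \K$, through which the $d_i$--skeleton of $\Sigma^i I$ factors. Then let $d_{i-1} \geq d_i$ be an upper bound for the dimensions of the cells of $K_i$.

We may assume that $N=0$. If $C^{(c)}$ is the $c$--skeleton of $C$, then $I \sm_R (C/C^{(c)})$ is $(c+1)$--connective, so the given map factors through $I \sm_R C^{(c)}$. It therefore suffices to prove the following for $-1 \leq i \leq c$. \emph{If $C$ has cells in dimensions $0, \dots, i$, and $P$ is finite of dimension at most $d_i$, then every map $g: P \ra I \sm_R C$ factors through a module filtered by finite wedges of copies of $K_0, \dots, K_i$.}

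For $i=-1$ we have $C=0$. For $i \geq 0$, let $C'$ be the $(i-1)$--skeleton of $C$. Then $I \sm_R (C/C')$ is a wedge of copies of $\Sigma^i I$. The map from $P$ to this wedge factors through a finite wedge of $d_i$--skeleta, and so through a finite wedge $K''$ of copies of $K_i$. Let $P'$ be the fiber of $P \ra K''$. It is finite of dimension at most $d_{i-1}$, and the restriction of $g$ to $P'$ lifts to $I \sm_R C'$. By induction, this lift factors through a module $K'$ filtered by wedges of $K_0, \dots, K_{i-1}$. Then $g$ factors through the pushout $K$ of $K' \leftarrow P' \ra P$, and there is a cofibration sequence $K' \ra K \ra K''$.
\end{proof}

\section{Proof of \thmref{main thm}: part 1} \label{part 1}

In this section and the next, $V$ is a finite $(n+1)$--connected complex with $\Omega V$ acyclic. We put
$$ G = \Omega V \text{ \quad and \quad } B = G \vee \Sigma G,$$
and use the notation of \secref{module section}. Both spaces are $n$--connected and acyclic, and we give them CW structures with finite skeleta.

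\begin{lem}
The space $B$ satisfies $(\ast)$.
\end{lem}
\begin{proof}
The fiber of the retraction $B \ra G$ is $\Sigma A$, where $A = G \sm (\Omega G)_+$ is $n$--connected and acyclic. Thus
$$(\Omega B)\cov{n} \simeq (\Omega G)\cov{n} \times \Omega \Sigma A.$$
The factors are acyclic by Lemmas \ref{double loop lemma} and \ref{cone lemma}.
\end{proof}

Let $B^{(N)}$ be the $N$--skeleton of $B$. We first solve the stable version of our problem.

\begin{lem} \label{stable lemma}
There are an integer $c_1$ and a denominator $j_1$ with the following property. For every $N$, there is a finite spectrum $D_N$, with cells in dimensions between $N+1$ and $N+c_1$, and a map $D_N \ra \Sinfty(B/B^{(N)})$ whose cofiber $Q_N$ is annihilated by $j_1$.
\end{lem}
\begin{proof}
By \corref{bounded cor}, $\Sinfty G$ is annihilated by a denominator $j$. Let $M = M(j)$, with cells in dimensions between $0$ and $d$, where $d \geq 1$. Then $\Sinfty G$ is a wedge summand of $M \sm G$. Let $\varphi$ be the self map of $M \sm G$ that projects onto the complementary summand. The cofiber of $\varphi$ is $\Sinfty G \vee \Sigma \Sinfty G = \Sinfty B$.

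For dimension reasons, $\varphi$ restricts to a map
$$ M \sm G^{(N)} \ra M \sm G^{(N+d)}.$$
Its cofiber $E_N$ is a finite spectrum of dimension at most $N+2d$, with a map $E_N \ra \Sinfty B$. Let $Q_N$ be the cofiber of this last map. There is a cofibration sequence
$$ M \sm (G/G^{(N)}) \ra M \sm (G/G^{(N+d)}) \ra Q_N.$$
So $Q_N$ is $(N+2)$--connective. If $j'$ annihilates $M$, then $j_1 = j' \sm j'$ annihilates $Q_N$, by \lemref{denominator lemma}.

By the connectivity of $Q_N$, the map $\Sinfty B^{(N)} \ra \Sinfty B$ lifts to $E_N$. Let $D_N$ be the cofiber of the lift. It is finite of dimension at most $N+2d$, and there is a cofibration sequence
$$ D_N \ra \Sinfty(B/B^{(N)}) \ra Q_N,$$
which shows that $D_N$ is $(N+1)$--connective. Take $c_1 = 2d$.
\end{proof}

\begin{prop} \label{approximation prop}
There are an integer $c \geq 1$ and a denominator $j_2$ with the following property. For all large $N$, there is a finite complex $Z_N$ of dimension at most $N+c$, and an $(N-c)$--connected map $Z_N \ra B$, such that $j_2$ annihilates $\Sinfty(B/Z_N)$. In particular, $Z_N$ is acyclic.
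\end{prop}
\begin{proof}
Let $C = C(B^{(N)})$. This module is $(N+1)$--connective, and $\eps C = \Sinfty(B/B^{(N)})$. The map of \lemref{stable lemma} extends to a module map $R \sm D_N \ra \eps C$. By (\ref{I sequence}), the obstruction to lifting it to $C$ is the composite
$$ R \sm D_N \ra \eps C \ra I \sm_R \Sigma C.$$
By \lemref{uniform lemma}, applied with the constant $c_1$, this composite factors through a module $K$ filtered by finite wedges of the modules $\Sigma^N K_0, \dots, \Sigma^N K_{c_1}$. Let $P$ be the fiber of $R \sm D_N \ra K$. Then $P \ra R \sm D_N \ra \eps C$ lifts to a map
$$g: P \ra C.$$

By adjunction, $\eps g$ is the composite $\eps P \ra D_N \ra \eps C$. Thus there is a cofibration sequence
$$ \eps K \ra \operatorname{cofiber}(\eps g) \ra Q_N.$$
For each $i$, choose a denominator that annihilates the finite acyclic spectrum $\eps K_i$, and let $j_2$ be the smash product of these with $j_1$. Then $j_2$ is independent of $N$, and it annihilates the cofiber of $\eps g$ by \lemref{denominator lemma}(b).

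The cells of $P$ come from those of $D_N$ and of the modules $\Sigma^{N-1}K_i$. So there is a constant $c \geq 1$, independent of $N$, such that they have dimensions between $N-c+1$ and $N+c$. When $N \geq 3c$, we can apply \lemref{attaching lemma} to $g$, with $Y = B^{(N)}$ and $k = N-c$. The result is a finite complex $Z_N$, of the stated dimension and connectivity, for which $\Sinfty(B/Z_N) = \eps C(Z_N)$ is the cofiber of $\eps g$.

Finally, $Z_N$ is acyclic because $B$ and $B/Z_N$ are.
\end{proof}

\section{Proof of \thmref{main thm}: part 2} \label{part 2}

Now assume that $V$ is $(n+2)$--connected. Then $\Omega B$ is $n$--connected, and so is acyclic by ($\ast$). In other words, $I$ is acyclic. Our goal is the following.

\begin{prop} \label{loop prop}
For all large $N$, the space $\Omega Z_N$ is acyclic.
\end{prop}

We will compare $Z_N$ with a much better approximation to $B$, built from $Z_N$ in a way to which \lemref{cone lemma} applies.

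\begin{defn}
A sequence of spectra $(Q_N)$, defined for large $N$, is \emph{tame} if the following holds. For each $a$ there is a single denominator which, for all large $N$, annihilates every map to $Q_N$ from a finite spectrum of dimension at most $N+a$.
\end{defn}

A sequence whose terms are all annihilated by one denominator is tame.

\begin{lem} \label{tame lemma}
\begin{itemize}
\item[(a)] Given cofibration sequences $Q'_N \ra Q_N \ra Q''_N$, if $(Q'_N)$ and $(Q''_N)$ are tame, then so is $(Q_N)$.
\item[(b)] The sequence $(C(Z_N))$ is tame.
\end{itemize}
\end{lem}
\begin{proof}
(a) Given $a$, choose $j'': J'' \ra S$ for the sequence $(Q''_N)$ and the integer $a$. Then choose $j'$ for the sequence $(Q'_N)$ and the integer $a + \dim J''$. If $f: D \ra Q_N$ is a map with $D$ finite of dimension at most $N+a$, then $j'' \sm f$ lifts to $Q'_N$, and $j'$ annihilates the lift.

(b) The sequence $(\eps C(Z_N))$ is tame by \propref{approximation prop}. By (a) and (\ref{I sequence}), it remains to treat $(I \sm_R C(Z_N))$. The module $C(Z_N)$ is $(N-c)$--connective. Let $K_0, \dots, K_{a+c}$ be given by \lemref{uniform lemma} for the constant $a+c$, where $a \geq 0$. If $D$ is finite of dimension at most $N+a$, then every module map $R \sm D \ra I \sm_R C(Z_N)$ factors through a module $K$ filtered by wedges of the modules $\Sigma^{N-c}K_i$.

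Each $K_i$ is acyclic, by (\ref{I sequence}), since $I$ and $\eps K_i$ are. By \lemref{denominator lemma}(c), each $K_i$ is annihilated by a denominator. The smash product of these denominators annihilates every such $K$.
\end{proof}

\begin{lem} \label{improvement lemma}
Fix $b \geq -c$. For all large $N$, the map $Z_N \ra B$ factors as $Z_N \ra W_N \ra B$, where $W_N \ra B$ is $(N+b)$--connected, $\Omega Z_N \ra \Omega W_N$ is an $L$--equivalence, and the sequence $(C(W_N))$ is tame.
\end{lem}
\begin{proof}
For $b=-c$, take $W_N = Z_N$. Suppose that we have spaces $W_N$ for some $b$. Put $k = N+b$, and let $F_N$ be the fiber of $W_N \ra B$. It is $(k-1)$--connected, and $C(W_N) \simeq \Sinfty \Sigma F_N$.

By tameness, there is a denominator $j$, independent of $N$, such that every map $S^k \ra \Sinfty F_N$ extends over $\Sigma^k M$, where $M = M(j)$. Since $M$ is fixed, the Freudenthal theorem has two consequences when $N$ is large. First, $\Sigma^k M \simeq \Sinfty \Sigma M'$ for a simply connected finite complex $M'$. Second, every map $\Sigma^k M \ra \Sinfty F_N$ comes from a map $\Sigma M' \ra F_N$.

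Thus there are a wedge $A$ of copies of $M'$ and a map $\Sigma A \ra F_N$ that is onto on $k$th stable homotopy groups. Let $W'_N = W_N \cup C\Sigma A$. By \lemref{cone lemma}, $\Omega W_N \ra \Omega W'_N$ is an $L$--equivalence. By (\ref{cone sequence}), there is a cofibration sequence
$$ R \sm \bigvee \Sigma^{k+1}M \ra C(W_N) \ra C(W'_N).$$
The first two terms are $(k+1)$--connective, and the first map is onto on $\pi_{k+1}$. So $C(W'_N)$ is $(k+2)$--connective. The fiber of $W'_N \ra B$ is simply connected, so this map is $(k+1)$--connected.

The first term is annihilated by any denominator that annihilates $M$. So $(C(W'_N))$ is tame by \lemref{tame lemma}(a), and the spaces $W'_N$ serve for $b+1$.
\end{proof}

\begin{proof}[Proof of \propref{loop prop}]
The complex $Z_N$ has dimension at most $N+c$, and $Z_{N+2c} \ra B$ is $(N+c)$--connected. So $Z_N \ra B$ lifts to a pointed map
$$ u_N: Z_N \ra Z_{N+2c}.$$
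Take $W_N$ as in \lemref{improvement lemma}, with $b = 3c$. Since $Z_{N+2c}$ has dimension at most $N+3c$, its map to $B$ lifts to $W_N$. The composite of this lift with $u_N$ is homotopic to the given map $Z_N \ra W_N$, because the two agree in $B$ and $\dim Z_N < N+3c$. As $\Omega Z_N \ra \Omega W_N$ is an $L$--equivalence, the map
$$ (\Omega u_N)_*: \pi_*(L\Sinfty \Omega Z_N) \ra \pi_*(L\Sinfty \Omega Z_{N+2c})$$
is injective for all large $N$.

The mapping telescope of $Z_N \ra Z_{N+2c} \ra Z_{N+4c} \ra \cdots$ is equivalent to $B$. Both $\Omega$ and $L$ commute with telescopes. So $\pi_*(L\Sinfty \Omega Z_N)$ injects into $\pi_*(L\Sinfty \Omega B)$, which is zero.
\end{proof}

\section{Proof of \thmref{main thm}: part 3} \label{part 3}

Call a simply connected space $X$ \emph{approximable} if, for every $N$, there is an $N$--connected map $Z \ra X$ with $Z$ finite and acyclic. Call $X$ \emph{strongly approximable} if $\Omega Z$ can also be taken to be acyclic.

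An approximable space $X$ is a mapping telescope of its approximations. To see this, choose maps $Z_i \ra X$ with connectivities tending to infinity, so that the connectivity of each is at least the dimension of the previous complex, and lift $Z_i \ra X$ to $Z_{i+1}$. In particular, $X$ is acyclic.

\begin{proof}[Proof of \thmref{loop thm}]
Let $G = \Omega V$ and $B_k = G \vee \Sigma^k G$. By \propref{approximation prop}, $B_1$ is approximable. By \propref{loop prop}, it is strongly approximable if $V$ is $(n+2)$--connected. We show that the same statements hold for $B_k$, for all odd $k$. This suffices, since the projection $B_k \ra G$ is $k$--connected.

Consider the map
$$ \Sigma^k B_1 = \Sigma^k G \vee \Sigma^{k+1}G \ra G \vee \Sigma^k G = B_k$$
which is the identity on $\Sigma^k G$ and is trivial on $\Sigma^{k+1}G$. Its cofiber is $B_{k+2}$. Given $N \geq 2$, choose an $N$--connected approximation $A \ra B_1$. Then choose an approximation $Z \ra B_k$ whose connectivity is at least $N$ and at least $\dim \Sigma^k A$. The map $\Sigma^k A \ra B_k$ lifts to $Z$. The cofiber $Z'$ of the lift is finite and acyclic, and has an $N$--connected map to $B_{k+2}$. If $\Omega Z$ is acyclic, then so is $\Omega Z'$, by \lemref{cone lemma}.
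\end{proof}

\begin{prop} \label{EM prop}
For $i \geq n+1$, the space $K(\Z/p,i)$ is approximable.
\end{prop}
\begin{proof}
Fix $N \geq 1$. We first find a finite acyclic spectrum $F$ and a map $F \ra H\Z/p$ with $N$--connective fiber. Start with $F = 0$. Suppose that the fiber $\Phi$ is $k$--connective. It is acyclic, and $\pi_k(\Phi)$ is finite. By \lemref{denominator lemma}, each element of $\pi_k(\Phi)$ extends to a map $\Sigma^k M(j) \ra \Phi$ for some $j$. Coning off these finitely many spectra in $F$ makes the fiber $(k+1)$--connective. Repeating this gives $F$.

For large $m$, we have $\Sigma^m F \simeq \Sinfty V_m$, where $V_m$ is the suspension of a simply connected finite acyclic complex. Then $\Omega V_m$ is acyclic by \lemref{cone lemma}. If $m > N$, the adjoint map $V_m \ra K(\Z/p,m)$ is $(m+N)$--connected.

Now suppose that $k \geq n+2$, and that we have a $(k+N)$--connected map $V_k \ra K(\Z/p,k)$ with $V_k$ finite and $\Omega V_k$ acyclic. Then $V_k$ is $(k-1)$--connected. \thmref{loop thm} gives a finite acyclic complex $V_{k-1}$ and a $(k-1+N)$--connected composite
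$$ V_{k-1} \ra \Omega V_k \ra K(\Z/p,k-1).$$
If $k \geq n+3$, it also lets us take $\Omega V_{k-1}$ to be acyclic, and we can continue. Starting with $m \geq i$, we reach $V_i$.
\end{proof}

\begin{lem} \label{fibration lemma}
Let $E \ra Y$ be a fibration over a finite complex, with approximable fibers. For every $N$, there is an $N$--connected $L$--equivalence $Y' \ra E$ with $Y'$ a finite complex.
\end{lem}
\begin{proof}
We use induction on the number of cells of $Y$, starting with the empty complex. Let $Y = Y_0 \cup D^r$. Then $E$ is the pushout of
$$ E_0 \leftarrow S^{r-1} \times F \ra D^r \times F,$$
where $E_0$ is the restriction to $Y_0$ and $F$ is a fiber. Choose an $N$--connected approximation $A \ra F$. This is an $L$--equivalence, since both spaces are acyclic. By induction, choose an $L$--equivalence $Y'_0 \ra E_0$, with $Y'_0$ finite, whose connectivity is at least $N$ and at least $\dim (S^{r-1} \times A)$. The map $S^{r-1} \times A \ra E_0$ lifts to $Y'_0$. Let $Y'$ be the pushout of
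$$ Y'_0 \leftarrow S^{r-1} \times A \ra D^r \times A.$$
Then $Y' \ra E$ is a pushout of three $N$--connected $L$--equivalences, and so is one itself.
\end{proof}

\begin{proof}[Proof of \thmref{main thm}]
Suppose that $B$ is $n$--connected. It is built from a point by finitely many fibrations with fibers $K(\Z/p,i)$, where $i \geq n+1$. Let $B'' \ra B'$ be one of these, and assume that $B'$ is approximable. Pull the fibration back along an $N$--connected approximation $Y \ra B'$. The total space $E$ is acyclic, and $E \ra B''$ is $N$--connected. By \propref{EM prop} and \lemref{fibration lemma}, $E$ is approximable. As $N$ was arbitrary, so is $B''$. By induction, $B$ is approximable.

An approximation $Z \ra B$ is a finite $p$--torsion complex of type at least $n+1$. Taking its wedge with a highly connected complex of type $n+1$, mapped trivially to $B$, makes the type exactly $n+1$. So (a) implies (b).

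The argument at the start of this section shows that (b) implies (c). If (c) holds, then $\widetilde{K(n)}_*(B) = 0$, and (a) follows from \propref{lower bound} and the Hurewicz theorem.
\end{proof}

\begin{rem}
The denominators and the modules $K_i$ were found by compactness arguments. The proof therefore gives no explicit bound on the dimension of $Z$, or on its number of cells.
\end{rem}

\section{Applications} \label{applications}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of \corref{skeleton cor}]
We may assume that $N \geq \dim X$ and $N \geq 2$. The $N$th Postnikov section $B$ of $X$ is $n$--connected and $p$--finite. Choose an $(N+1)$--connected map $Z \ra B$ as in \thmref{main thm}(b). The map $X \ra B$ lifts to $Z$, and the lift is an isomorphism on homotopy groups through degree $N$. It is thus an $N$--connected map of simply connected finite complexes. So, up to homotopy, $Z$ is obtained from $X$ by attaching finitely many cells of dimension greater than $N$.
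\end{proof}

\begin{proof}[Proof of \corref{class cor}]
Let $E$ be the fiber of $x: Y \ra K(\Z/p,i)$. The fibers of $E \ra Y$ are copies of $K(\Z/p,i-1)$, which is approximable and acyclic. By \lemref{fibration lemma}, there is a finite complex $Y'$ with $L$--equivalences $Y' \ra E \ra Y$. Let $f$ be their composite.
\end{proof}

\begin{proof}[Proof of \corref{classification cor}]
For $t \geq 2$, apply \propref{lower bound} and \corref{bottom cell cor}, with $n = t-1$, to the space being suspended. For $t=1$, use Moore spaces.
\end{proof}

\subsection{Proof of \thmref{finitary thm}}

Let $K = K(\Z/p,n+1)$. It suffices to show that $P_{\Sigma Z}$ kills $\Sigma W$ and that $P_{\Sigma W}$ kills $\Sigma Z$. The last assertion of the theorem then holds because $\Sigma Z$ is finite.

By \propref{lower bound} and (\ref{classification}), $P_{\Sigma Z}$ kills the suspension of every finite $p$--torsion complex of type $n+1$. In particular, it kills $\Sigma V$. By \thmref{main thm}(c), $\Sigma K$ is a mapping telescope of such suspensions, so it is killed as well. Thus $P_{\Sigma Z}$ kills $\Sigma W$.

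For the converse, note that $P_{\Sigma W}$ kills $K(\Z/p,n+2)$, by (N1). By (N2) and passage to filtered colimits, it kills every $(n+1)$--connected GEM with $p$--torsion homotopy groups.

Let $E_i = P_{\Sigma^i Z}(\Sigma Z)$ for $i \geq 1$, so that $E_1 \simeq *$. These spaces are simply connected with $p$--torsion homotopy groups. The space $E_i$ is obtained from $E_{i+1}$ by attaching cells of dimension at least $n+i+2$, so the fiber of $E_{i+1} \ra E_i$ is $(n+1)$--connected. By (N3), it is a GEM. By (N2) and induction, $P_{\Sigma W}$ kills every $E_i$.

By (\ref{classification}), $P_{\Sigma W}$ kills $\Sigma^i Z$ when $i$ is large. For such $i$ we have
$$P_{\Sigma W}(\Sigma Z) \simeq P_{\Sigma W}E_i \simeq *. \qed$$

\subsection{Comparison with complexes having free cohomology} \label{margolis subsection}

Let $p=2$, and let $A(n)$ be the subalgebra of the Steenrod algebra generated by $Sq^1, Sq^2, \dots, Sq^{2^n}$. The complexes of \cite{mitchell}, and for $n=1$ those of \cite{bbkl}, have cohomology that is free over $A(n)$. This is what makes their $K(n)$--homology vanish. It also prevents them from desuspending very far.

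Suppose that the reduced cohomology of a space is nonzero and free over $A(n)$. The top class of $A(n)$ is the Milnor basis element $Sq(2^{n+1}-1, \dots, 3, 1)$, which has excess $2^{n+2}-n-3$. It acts nontrivially on a class of lowest degree. By instability, that degree is at least $2^{n+2}-n-3$. For $n = 1, 2, 3, 4$ these bounds are $4$, $11$, $26$, $57$, while \corref{bottom cell cor} gives complexes with bottom cells in dimensions $2$, $3$, $4$, $5$. So the complexes of lowest connectivity cannot be found by constructing $A(n)$--free modules.

\begin{thebibliography}{BBKL24}

\bibitem[BBKL24]{bbkl} W.~Balderrama, J.~Barhite, N.~J.~Kuhn, and D.~M.~Larson, {\em Type 2 complexes constructed from Brown--Gitler spectra}, preprint, 2024. arXiv:2409.16384.

\bibitem[BHS26]{bhs} S.~Barkan, G.~Heuts, and Y.~Shi, {\em On periodic homotopy and homology equivalences of spaces}, preprint, 2026. arXiv:2604.10867.

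\bibitem[B82]{b82} A.~K.~Bousfield, {\em On homology equivalences and homological localizations of spaces}, Amer. J. Math. {\bf 104} (1982), 1025--1042.

\bibitem[B94]{b94} A.~K.~Bousfield, {\em Localization and periodicity in unstable homotopy theory}, J. Amer. Math. Soc. {\bf 7} (1994), 831--873.

\bibitem[B01]{b01} A.~K.~Bousfield, {\em On the telescopic homotopy theory of spaces}, Trans. Amer. Math. Soc. {\bf 353} (2001), 2391--2426.

\bibitem[CSY22]{csy} S.~Carmeli, T.~M.~Schlank, and L.~Yanovski, {\em Ambidexterity in chromatic homotopy theory}, Invent. Math. {\bf 228} (2022), 1145--1254.

\bibitem[CN86]{cn} F.~R.~Cohen and J.~A.~Neisendorfer, {\em Note on desuspending the Adams map}, Math. Proc. Cambridge Philos. Soc. {\bf 99} (1986), 59--64.

\bibitem[DF96]{df} E.~Dror Farjoun, {\em Cellular spaces, null spaces and homotopy localization}, Lecture Notes in Math. 1622, Springer, 1996.

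\bibitem[DS95]{ds} E.~Dror Farjoun and J.~H.~Smith, {\em Homotopy localization nearly preserves fibrations}, Topology {\bf 34} (1995), 359--375.

\bibitem[H21]{heuts} G.~Heuts, {\em Lie algebras and $v_n$--periodic spaces}, Ann. of Math. {\bf 193} (2021), 223--301.

\bibitem[HS98]{hs} M.~J.~Hopkins and J.~H.~Smith, {\em Nilpotence and stable homotopy theory. II}, Ann. of Math. {\bf 148} (1998), 1--49.

\bibitem[K08]{kuhn guide} N.~J.~Kuhn, {\em A guide to telescopic functors}, Homology Homotopy Appl. {\bf 10} (2008), 291--319.

\bibitem[LS01]{ls} L.~Langsetmo and D.~Stanley, {\em Nondurable $K$--theory equivalence and Bousfield localization}, $K$--Theory {\bf 24} (2001), 397--410.

\bibitem[Mil92]{miller} H.~R.~Miller, {\em Finite localizations}, Bol. Soc. Mat. Mexicana {\bf 37} (1992), 383--389.

\bibitem[Mit85]{mitchell} S.~A.~Mitchell, {\em Finite complexes with $A(n)$--free cohomology}, Topology {\bf 24} (1985), 227--248.

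\bibitem[N92]{neeman} A.~Neeman, {\em The connection between the $K$--theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. {\bf 25} (1992), 547--566.

\bibitem[R92]{ravenel} D.~C.~Ravenel, {\em Nilpotence and periodicity in stable homotopy theory}, Annals of Mathematics Studies 128, Princeton University Press, 1992.

\bibitem[RW80]{rw} D.~C.~Ravenel and W.~S.~Wilson, {\em The Morava $K$--theories of Eilenberg--MacLane spaces and the Conner--Floyd conjecture}, Amer. J. Math. {\bf 102} (1980), 691--748.

\bibitem[T97]{thomason} R.~W.~Thomason, {\em The classification of triangulated subcategories}, Compositio Math. {\bf 105} (1997), 1--27.

\end{thebibliography}

\end{document}
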